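\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\sn}{\mathcal{S}_N}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\tv}{\tilde v}
\newcommand{\tu}{\tilde u}
\newcommand{\tnu}{\tilde\nu}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Activated aging for spherical $p$-spin glasses]{Activated aging for Langevin dynamics of spherical $p$-spin glasses, for every $p\geq 3$}
\author{Claude}
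\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of the spherical pure $p$-spin model, cooled at a finite rate from infinite temperature to a temperature slightly below the dynamical transition. For every fixed $p\geq3$ we prove that the system ages on time scales $t=e^{\gamma N}$, for most $\gamma$ in an interval. The mean squared overlap between the times $t$ and $(1+\theta)t$ stays bounded away from zero for each $\theta$, and it tends to zero as $\theta\to\infty$. The time needed to forget a configuration is therefore proportional to the age of the system, as in Bouchaud's trap model. The dynamics is not a time change of a free motion, and $p$ is not assumed to be large.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

A glass that has waited for a time $t$ needs a further time of order $t$ to lose the memory of its state. The trap model of Bouchaud and Dean \cite{B92}, \cite{BD95} explains this by activation. The system keeps finding deeper wells, and at age $t$ it has a good chance of sitting in a well whose lifetime is comparable to $t$. Much work has gone into deriving this picture from the microscopic dynamics of a mean-field spin glass, on time scales that grow with the dimension $N$.

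The derivation has been very successful for Random Hopping Time (RHT) dynamics, which are time changes of the simple random walk on the hypercube. Aging was proved for the Random Energy Model (REM) in \cite{BBG}, \cite{BC08}, and for $p$-spin models with $p\geq3$ on exponential time scales in \cite{BBC}, \cite{BG13}. Ben Arous and G\"un \cite{BGun} reached all $p\geq2$ on sub-exponential time scales, where they found extremal aging; see also \cite{BGS}, and \cite{CLMS} for a log-correlated landscape. All these proofs use the fact that the path of the dynamics does not depend on the disorder.

The dynamics one would like to understand, Glauber and Langevin dynamics, lack this property: their paths are steered by the energy. Whether the trap picture survives for them was left open in \cite{BBC}. The proofs of activated aging for such dynamics in the literature concern the REM \cite{CW}, \cite{G19}, where energies are independent and a trap is a single configuration; see also the discussion in \cite{GG}. For a correlated model with small $p$ even the definition of a trap is delicate, and simulations of the Ising $3$-spin model find only qualitative agreement with the trap model \cite{SC}.

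In this paper we prove activated aging for the Langevin dynamics of the spherical $p$-spin model, the standard mean-field model of a glass, for every $p\geq3$. Below we define the model and state the aging theorem, followed by a theorem on the quantity that replaces the clock process. We then compare with earlier work and outline the proofs.

\subsection{The Model}
Fix $p\geq3$. Let $\sn$ be the sphere of radius $\sqrt N$ in $\R^N$, with uniform probability measure $dx$, gradient $\nabla$ and Laplacian $\Delta$. We write $\hx=x/\sqrt N$, and $R(x,y)=\langle\hx,\hy\rangle$ for the overlap. The Hamiltonian is $-H$, where
\begin{equation}
H(x)=\sqrt N\,\langle J,\hx^{\otimes p}\rangle
\end{equation}
and the tensor $J=(J_I)$, $I\in\{1,\dots,N\}^p$, has i.i.d.\ standard normal entries. Thus wells of the energy are local maxima of $H$. The symbols $\pro$ and $\E$ refer to $J$, and $\mathbf E$ is the expectation over the dynamics with $J$ fixed.

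Langevin dynamics at inverse temperature $b$ is the diffusion with generator $L_b=\Delta+b\nabla H\cdot\nabla$. It is reversible for the weight
\[
w_b(x)=\exp\big(bH(x)-b^2N/2\big),
\]
which is normalized so that $\E w_b(x)=1$. The dynamical transition \cite{CHS} is at the inverse temperature $\beta_d$ given by
\begin{equation}\label{betad}
\beta_d^2=\min_{0<s<1}\frac{1}{ps^{p-2}(1-s)}=\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}.
\end{equation}
The minimum is attained at $q_d=(p-2)/(p-1)$.

We prepare the system by cooling it during a time $T$ that does not depend on $N$. The process $\sigma(s)$, $s\geq-T$, starts from the uniform measure. On $[-T,0]$ it runs at inverse temperature $b(s)=\beta(1+s/T)$, and after time $0$ it runs at inverse temperature $\beta$. We write $\nu_s$ for the law of $\sigma(s)$ given $J$, and also for its density. We call $\nu=\nu_0$ the \emph{cooled state}, and we put $L=L_\beta$ and $w=w_\beta$.

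\subsection{Aging on exponential time scales}
Our two-time correlation function is
\begin{equation}
C_N(t,\theta)=\mathbf E\big[R\big(\sigma(t),\sigma((1+\theta)t)\big)^2\big].
\end{equation}

\begin{theorem}\label{thm1}(Activated aging for every $p\geq3$)

For every $p\geq3$ there are $\delta_0,c_0>0$ such that the following holds for $\beta=\beta_d+\delta$ with $0<\delta<\delta_0$. There are constants $T_0,c,C\in(0,\infty)$, depending only on $p$ and $\beta$, such that for all $T\geq T_0$ and $\theta_0<\infty$, with $\pro$-probability tending to one,
\begin{equation}\label{main}
c\,e^{-C\theta}\leq C_N(e^{\gamma N},\theta)\leq C\,\theta^{-1/4}\qquad\text{for all }\theta\in(0,\theta_0]
\end{equation}
holds for all $\gamma\in(0,c_0\delta^{3/2}]$ outside a set of Lebesgue measure at most $9\delta^2$.
\end{theorem}

\begin{remark}
The constants in \eqref{main} do not depend on $\theta_0$. So at age $t=e^{\gamma N}$, the lag at which the correlation first falls below a small fixed level lies between two constant multiples of $t$. The exceptional set may depend on $N$ and $J$. It occupies a fraction $O(\sqrt\delta)$ of the interval.
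\end{remark}

\begin{remark}
We do not prove that $C_N$ converges, and we do not obtain the arcsine law. We also do not treat temperatures far below the transition, or Ising spins.
\end{remark}

\subsection{The index of the clock}
For RHT dynamics, aging is deduced from a limit theorem for the clock process. Here there is no time change, and we use instead
\begin{equation}\label{defM}
M(t)=\min\Big\{\int\big(v^2+t|\nabla v|^2\big)w\,dx:\ v>0,\ \int\log v\,d\nu=0\Big\}
\end{equation}
and the \emph{index}
\[
\alpha(t)=1-\frac{d\log M(t)}{d\log t}.
\]
The following interpretation is not needed in the proofs. The minimizer $v(x)$ is essentially the probability that the process started at $x$ returns to the cooled state before an exponential time of mean $t$, and $M(t)$ is the weight of the region accessible in time $t$. If the returns are renewals, the clock is a subordinator, and its Laplace exponent at $1/t$ is proportional to $M(t)/t$. For a stable subordinator, $\alpha(t)$ is the stability index. The value $1$ corresponds to a law of large numbers, and the value $0$ to the extremal regime of \cite{BGun}. Our second theorem places the dynamics strictly between the two.

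\begin{theorem}\label{thm2}(The index of the clock)

In the setting of Theorem \ref{thm1}:

{\it (i)} for each $\gamma\in[2\delta^2,c_0\delta^{3/2}]$, we have $\alpha(e^{\gamma N})\leq1-c$ with probability tending to one;

{\it (ii)} with probability tending to one, $\alpha(e^{\gamma N})\geq3/4$ for all $\gamma$ outside a set of Lebesgue measure at most $7\delta^2$.
\end{theorem}

\subsection{Discussion of the results}
The interval of time scales comes from the competition of two exponents. Slow cooling stays in equilibrium, to leading order, until $\beta_d$. At $\beta_d+\delta$ the free energy of the cooled state therefore lags behind by at most about $\delta^2N$. In contrast, the wells that carry the Gibbs measure have barriers at least of order $\delta^{3/2}N$. For $\delta^2\ll\gamma\ll\delta^{3/2}$ the system has time to renew itself through the cooled state, but not to reach these wells. We show that what holds it back is the escape time from shallower traps.

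Rigorous work on this dynamics has mostly followed two other lines. When $N\to\infty$ with time fixed, it is described by the equations of \cite{CHS}, \cite{CK}, proved in \cite{BDG06}. In that regime aging was proved for $p=2$ in \cite{BDG01}, and the energy reached at low temperature was identified in \cite{Sel}. No extensive barrier is crossed on such time scales. On exponential time scales there are bounds on spectral gaps and exit times \cite{GJ}, \cite{BJ}, and results on shattering \cite{BJ}, \cite{EMS}. These show that deep traps exist. They do not say which traps a cooled system occupies at a given age.

\subsection{Outline of the proofs}
We never define the traps, and we do not compute their lifetimes. The proof has four steps.

First, the cooled state satisfies a Poincar\'e inequality and is bounded by $e^{O(\delta^2N)}w$ on most of its mass. This forces the minimizer in \eqref{defM} to be almost constant under $\nu$, which is our substitute for a renewal property. Second, two independent samples from the accessible region are nearly orthogonal. Together with a pigeonhole argument for $M$, these two steps give the upper bound in \eqref{main}.

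Third, an accessible point $x$ is not close to any well of equilibrium depth. But if we resample only the couplings that involve the direction of $x$, from their law in the model planted at $x$, such a well appears next to $x$. By Gaussian integration by parts, the accessibility of $x$ must be sensitive to these couplings.

Fourth, the gradient in $J$ of the minimizer is a tensor-valued function on the sphere that varies slowly along the dynamics, on the time scale $t$. By the third step its value at $x$ involves the direction of $x$. A fixed tensor cannot involve many orthogonal directions, so the direction of $x$ must itself vary slowly. This gives the lower bound.

Several ingredients come from earlier work. Weak Poincar\'e inequalities were used to analyze annealing of spherical models, at higher temperatures, in \cite{HMRW}. Our cooling estimate combines the response equation of \cite{CHS}, \cite{CK} with the idea of \cite{CDK} that small entropy production enforces the fluctuation-dissipation relation. It is close in spirit to \cite{Sel} and \cite{LMRRW}, and the uniform control of Hessians follows \cite{Sub21}. The computation of the weight of bands around critical points follows \cite{BBM}, \cite{ABC}, \cite{Sub17}, \cite{BJ}. The second and third steps are forms of the cavity method.

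Section 2 studies the variational problem, and Section 3 contains the comparison with the planted model. The results on the cooled state are proved in Section 4, and the two theorems in Section 5.

\section{The auxiliary variational problem}

Throughout, $\beta=\beta_d+\delta$ with $\delta$ small, and
\[
\varepsilon=\tfrac32\delta^2,\qquad\eta=\tfrac1{10}\delta^2,\qquad t_-=e^{1.9\,\delta^2N}.
\]
The constant $c_0\leq1$ is fixed in \eqref{gamma}. A sequence $t=t_N$ is \emph{admissible} if $N^{-1}\log t$ converges to some $\gamma\in[2\delta^2,c_0\delta^{3/2}]$. Constants $c,C$ do not depend on $N$ or $t$, and $N$ is large. We write $\nn$ for any quantity bounded in norm by $Ce^{-c\sqrt N}$. Polynomial factors can be absorbed in $\nn$.

Let $P_s=e^{sL}$, let $\langle\cdot,\cdot\rangle_w$ be the inner product of $L^2(w\,dx)$, and put
\[
\cE(f,g)=\int\nabla f\cdot\nabla g\,w\,dx,\qquad\langle f,g\rangle_t=\langle f,g\rangle_w+t\,\cE(f,g).
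\]
We write $\cE(f)=\cE(f,f)$. For tensor-valued functions these forms are summed over components, and $|\cdot|$ is always the Euclidean norm. We use the matrix-valued function $X(x)=\hx\otimes\hx$, for which $\langle X(x),X(y)\rangle=R(x,y)^2$.

The next two statements are proved in Section 4. Let $H''$ be the Euclidean Hessian of $H$, and let $\xi(s)=s^p$.

\begin{lemma}\label{reg}
There are events $\Omega_N^0$ of probability at least $1-e^{-cN}$ on which the following holds. For $0\leq k\leq3$, the $k$th Euclidean derivative of $H$ has operator norm at most $CN^{1-k/2}$ on the ball of radius $\sqrt N$. For each $k\geq1$, uniformly in $J\in\Omega^0_N$ and $x_1,\dots,x_k\in\sn$,
\begin{equation}\label{free}
\frac1N\tr H''(x_1)\cdots H''(x_k)=\sum_{\pi}\prod_{\{i,j\}\in\pi}\xi''(R(x_i,x_j))+o(1),
\end{equation}
where $\pi$ runs over the non-crossing pairings of $\{1,\dots,k\}$.
\end{lemma}

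On $\Omega_N^0$ the Bakry--\'Emery curvature of $L_b$, $b\leq\beta$, is bounded below by a constant. Hence \cite[Sections 3.2 and 4.7]{BGL}, for $s$ in a bounded interval,
\begin{equation}\label{BE}
\begin{gathered}
|\nabla P_sf|\leq CP_s|\nabla f|,\qquad P_sf^2-(P_sf)^2\leq CP_s|\nabla f|^2,\\
|\nabla P_sf|\leq Cs^{-1/2}\|f\|_\infty.
\end{gathered}
\end{equation}
The same holds for $e^{sL_b}$. The first two bounds also hold for the propagators of the cooling stage, with the same proof.

\begin{proposition}\label{cool}
There is $T_0$ such that the following holds for $T\geq T_0$. There are events $\Omega_N\subset\Omega_N^0$ of probability at least $1-e^{-cN}$ on which

{\bf (i)} $\int w\,dx\leq e^{\eta N}$, $\ \int\log(\nu/w)\,d\nu\leq\varepsilon N$, and $\nu(\{\nu>e^{\varepsilon N}w\})\leq\nn$;

{\bf (ii)} every Lipschitz function $f$ satisfies
\begin{equation}\label{WP}
\Var_\nu f\leq Ce^{\varepsilon N}\cE(f)+\nn\,\|f\|_\infty^2.
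\end{equation}
Moreover,

{\bf (iii)} for each $r>0$, $\sup_z\nu(\{|R(\cdot,z)|\geq r\})\to0$ in probability;

{\bf (iv)} for every $J$ we have $|\log(\nu/w)|\leq\beta\max|H|+\beta^2N$, and the scores $s_I=\partial\log\nu/\partial J_I$ satisfy $\int s_I\,d\nu=0$ and $\int s_I^4\,d\nu\leq C$.
\end{proposition}

By summing over components, \eqref{WP} extends to vector- and matrix-valued functions.

For $t>0$, let $u$ be the positive solution of $(1-tL)u=\nu/(wu)$, that is,
\begin{equation}\label{EL}
\langle u,f\rangle_t=\int\frac fu\,d\nu\qquad\text{for all }f.
\end{equation}
The constants $\min\sqrt{\nu/w}$ and $\max\sqrt{\nu/w}$ are a subsolution and a supersolution, so there is a smooth solution between them. It is the unique maximizer of the strictly concave functional $2\int\log u\,d\nu-\|u\|_t^2$. By the implicit function theorem it is smooth in $(J,t)$. Taking $f=u$ gives $\|u\|_t=1$. Optimizing over constant multiples shows that the maximum equals $-1-\log M$, where $M=M(t)$, and that the minimizer in \eqref{defM} is $v=\sqrt M\,u$.

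We define a probability measure $\mu$, a measure $m\leq\mu$ and a matrix $Q$ by
\[
d\mu=(u^2+t|\nabla u|^2)\,w\,dx,\qquad dm=u^2w\,dx,\qquad Q=Q(t)=\int X\,dm.
\]
Differentiating the maximum in $t$ gives $d\log M/d\log t=t\,\cE(u)$. So $M$ is non-decreasing and
\begin{equation}\label{alpha}
\alpha(t)=m(\sn).
\end{equation}
On $\Omega_N$ we have, for all $t$,
\begin{equation}\label{Mbounds}
e^{-\varepsilon N}\leq M(t)\leq e^{\eta N}.
\end{equation}
For the upper bound use the test function $1$ in \eqref{defM}. For the lower bound apply Jensen's inequality to $M\geq\int v^2(w/\nu)\,d\nu$.

The following proposition is the renewal property.

\begin{proposition}\label{renew}
On $\Omega_N$, the following holds for all $t\geq t_-$.

{\bf (i)} $\int(\log v)^2d\nu\leq\nn$.

{\bf (ii)} There are a measure $\tnu\leq2\nu$ with $\|\tnu-\nu\|_{TV}\leq\nn$, and a function $\tv$, such that
\begin{equation}\label{tv}
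(1-tL)\tv=M\tnu/w,
\end{equation}
\[
0\leq\tv\leq\min(v,2),\qquad|\nabla\tv|\leq C,\qquad\|\tv\|_t^2\leq M,\qquad\|v-\tv\|_t^2\leq\nn M.
\]

{\bf (iii)} For Lipschitz $f$ with values in $[0,2]$, and $0\leq s\leq t$,
\begin{align}
|\nu_s(f)-\nu(f)|&\leq\big(2t\,\cE(f)/M\big)^{1/2}+\nn,\label{tr1}\\
m(f)&\leq2\nu(f)+2\big(t\,\cE(f)/M\big)^{1/2}+\nn.\label{tr2}
\end{align}
\end{proposition}

\begin{proof}
(i) With $f=1$, \eqref{EL} gives $\int u^{-1}d\nu=\int uw\,dx\leq e^{\eta N/2}$. Hence $\nu(\{u<e^{-\eta N}\})\leq e^{-\eta N/2}$. The function $f=\log\max(u,e^{-\eta N})$ has $\cE(f)\leq e^{2\eta N}/t$, and $|\log u|\leq CN$. Since $\varepsilon+2\eta<1.9\,\delta^2$, \eqref{WP} gives $\Var_\nu f\leq\nn$, and so $\Var_\nu\log u\leq\nn$. This is (i), because $\int\log v\,d\nu=0$.

(ii) Let $A=\{\nu\leq e^{\varepsilon N}w,\ \frac12\leq v\leq2\}$ and $\tnu=\mathbf 1_A\nu/v$. By (i), $\nu(A^c)\leq\nn$ and $\|\tnu-\nu\|_{TV}\leq\nn$. Define $\tv$ by \eqref{tv}. Since $(1-tL)v=M\nu/(wv)$, we have $0\leq\tv\leq v$, and
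\[
\|\tv\|_t^2=M\int_A\frac{\tv}v\,d\nu\leq M,\qquad\|v-\tv\|_t^2=M\int_{A^c}\frac{v-\tv}v\,d\nu\leq\nn M.
\]
The measure $\tnu$ vanishes on $\{\tv>2\}$. Testing \eqref{tv} against $(\tv-2)_+$ therefore gives $\tv\leq2$. It follows that $|L\tv|\leq(2+2Me^{\varepsilon N})/t\leq1$. The gradient bound now follows from \eqref{BE} and $\tv=P_1\tv-\int_0^1P_sL\tv\,ds$.

(iii) By \eqref{tv}, $\tnu(f-P_sf)=M^{-1}\langle\tv,f-P_sf\rangle_t$. The spectral theorem gives $\|f-P_sf\|_t^2\leq2t\,\cE(f)$, and \eqref{tr1} follows. Next, by (ii),
\[
m(f)-\nn\leq M^{-1}\langle\tv^2,f\rangle_w\leq2M^{-1}\langle\tv,f\rangle_w=2\tnu(f)-2tM^{-1}\cE(\tv,f).
\]
This gives \eqref{tr2}.
\end{proof}

We next differentiate $u$ in the disorder. Let $\mathcal H$ be the $L^2(w\,dx)$ space of pairs formed by a function and a vector field. Put $Df=(f,\sqrt t\,\nabla f)\in\mathcal H$ and $\bu=Du$. Functions act on $\mathcal H$ by multiplication, and
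\[
\langle Df,Dg\rangle=\langle f,g\rangle_t,\qquad\mu(f)=\langle f\bu,\bu\rangle.
\]
Write $\partial_I=\partial/\partial J_I$ and $h_I=\partial_IH$, so that $\sum_Ih_I^2=N$. The point of the next lemma is that the dependence of $\nu$ on $J$ contributes only a negligible error.

\begin{lemma}\label{deriv}
Let $t\geq t_-$. There is a self-adjoint operator $0\leq\Pi\leq1$ on $\mathcal H$ such that
\begin{equation}\label{du}
D\partial_Iu=-\beta\,\Pi(h_I\bu)+De_I.
\end{equation}
The error $\|e\|^2:=\sum_I\|e_I\|_t^2$ is at most $CN^p$ for every $J$, and $\E\|e\|^2\leq\nn$.
\end{lemma}

\begin{proof}
Let $B(f,g)=\langle f,g\rangle_t+\int fg\,u^{-2}d\nu$. Differentiating \eqref{EL} gives
\[
B(\partial_Iu,f)=-\beta\langle h_I\bu,Df\rangle+\int s_I\frac fu\,d\nu.
\]
For $\mathbf a\in\mathcal H$, let $g$ solve $B(g,f)=\langle\mathbf a,Df\rangle$ for all $f$, and put $\Pi\mathbf a=Dg$. Then $\Pi$ is symmetric and $\langle\mathbf a,\Pi\mathbf a\rangle=B(g,g)\geq\|\Pi\mathbf a\|^2$, so $0\leq\Pi\leq1$. We obtain \eqref{du} with
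\[
\|e_I\|_t\leq\sup\Big\{\int s_I\varphi\,d\nu:\ \varphi\text{ smooth},\ B(u\varphi,u\varphi)\leq1\Big\}.
\]
By \eqref{EL} with $f=u\varphi^2$,
\[
B(u\varphi,u\varphi)=2\int\varphi^2d\nu+t\int|\nabla\varphi|^2dm.
\]
So the functions $\varphi$ in the supremum satisfy $\nu(\varphi^2)\leq1$. Hence $\|e_I\|_t\leq C$ for every $J$.

Now assume $\Omega_N$. Let $\varphi_\Lambda$ be $\varphi$ truncated at $\pm\Lambda$, with $\Lambda\geq1$. The function $\varphi_\Lambda\min(v,1)$ has Dirichlet form at most $4\Lambda^2M/t$. By \eqref{WP} and Proposition \ref{renew}(i), $\Var_\nu\varphi_\Lambda\leq\nn\Lambda^2$. Since $s_I$ is centered and has a bounded fourth moment, H\"older's inequality gives
\[
\int s_I\varphi\,d\nu\leq\nn\Lambda+C\nu(\{|\varphi|>\Lambda\})^{1/4}\leq\nn\Lambda+C\Lambda^{-1/2}.
\]
Taking $\Lambda=e^{c\sqrt N}$ with $c$ small, we get $\|e_I\|_t\leq\nn$ on $\Omega_N$.
\end{proof}

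\begin{proposition}\label{orth}
If $t$ is admissible, then $\E\iint R^2\,d\mu\,d\mu\to0$. In particular $\E|Q(t)|^2\to0$.
\end{proposition}

\begin{proof}
We write $[\,\cdot\,]$ for the integral against $\mu(dx)\mu(dy)$. Fix $r>0$, depending only on $p$, such that
\begin{equation}\label{defr}
p\beta^2r^{p-2}(1+2r^2)\leq\tfrac14\qquad\text{for all }\beta\leq\beta_d+1.
\end{equation}

We first exclude overlaps larger than $r$. Let $A_z=\{x:r/2\leq|R(x,z)|\leq r\}$. We have $\E w(x)w(z)=e^{N\beta^2R^p}$, and $\beta^2s^p+\frac12\log(1-s^2)\leq-r^2/12$ for $r/2\leq|s|\leq r$. Therefore
\begin{equation}\label{pairs}
\E\int w(z)\int_{A_z}w(x)\,dx\,dz\leq e^{-Nr^2/12+o(N)}.
\end{equation}
Work on $\Omega_N$, and let $d\tilde\mu=M^{-1}(\tv^2+t|\nabla\tv|^2)w\,dx$. By Proposition \ref{renew}(ii), $\|\mu-\tilde\mu\|_{TV}\leq\nn$ and $\tilde\mu\leq C(t/M)w$. Let $\chi_z$ be a smooth cutoff function of $R(\cdot,z)$, equal to $1$ for $|R|\geq r$ and to $0$ for $|R|\leq r/2$. Testing \eqref{tv} against $\chi_z\tv$ gives
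\[
\tilde\mu(\chi_z)\leq\nu(\chi_z)+\frac{Ct}M\int_{A_z}w\,dx.
\]
Integrate this against $\tilde\mu(dz)$. The first term tends to zero by Proposition \ref{cool}(iii). The second does by \eqref{Mbounds} and \eqref{pairs}, because $2(\gamma+\varepsilon)<r^2/12$ for small $\delta$. Hence
\begin{equation}\label{nolarge}
\E[\mathbf 1\{|R|\geq r\}]\to0.
\end{equation}

Now let $S_{ij}=\mu(\hx_i\hx_j)$, so that $[R^2]=\sum_{i,j}S_{ij}^2$. The measure $\mu$ is equivariant under orthogonal transformations of $J$. This has two consequences. First, for bounded $g$,
\begin{equation}\label{rot}
\E\Big[\sum_i\hx_i^2\hy_i^2\,g(R)\Big]=\frac1{N+2}\E\big[(1+2R^2)g(R)\big].
\end{equation}
In particular $\E\sum_iS_{ii}^2\leq3/N$. Second, for $j\neq i$ the reflection $x_i\mapsto-x_i$ shows that $S_{ij}$ has conditional mean zero given the couplings $J_I$ with $i\notin I$. By the Gaussian Poincar\'e inequality,
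\[
\E S_{ij}^2\leq\E\sum_{I\ni i}(\partial_IS_{ij})^2.
\]
By Lemma \ref{deriv},
\[
\partial_IS_{ij}=\beta\langle\hx_i\hx_j\bu,(1-2\Pi)h_I\bu\rangle+2\langle\hx_i\hx_j\bu,De_I\rangle,
\]
and $1-2\Pi$ is a contraction. For a contraction $V$ and two finite families of vectors, $\sum_{j,I}\langle\mathbf a_j,V\mathbf b_I\rangle^2$ is at most the product of the Hilbert--Schmidt norms of their Gram matrices. Each $I\ni i$ is obtained by inserting $i$ into a $(p-1)$-tuple at one of $p$ positions. Hence
\[
\sum_j\sum_{I\ni i}\langle\hx_i\hx_j\bu,(1-2\Pi)h_I\bu\rangle^2\leq pN\,[\hx_i^2\hy_i^2R^2]^{1/2}\,[\hx_i^2\hy_i^2R^{2p-2}]^{1/2}.
\]
Sum over $i$ and use the Cauchy--Schwarz inequality, \eqref{rot} and \eqref{nolarge}. We get
\[
\E[R^2]\leq2p\beta^2r^{p-2}(1+2r^2)\,\E[R^2]+o(1).
\]
By \eqref{defr}, $\E[R^2]\to0$. Finally $|Q|^2=\iint R^2\,dm\,dm\leq[R^2]$.
\end{proof}

\section{Comparison with the planted model}

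Let $G=(1-tL)^{-1}$, the transition kernel at an exponential time of mean $t$. We measure the persistence of the configuration on the time scale $t$ by
\begin{equation}\label{defK}
\cK=\cK(t)=\langle uX,G(uX)\rangle_w=\iint R(x,y)^2\,u(x)u(y)\,G(x,dy)\,w(x)\,dx.
\end{equation}
Without the factor $R^2$ the last integral is at most $1$. The aim of this section is the following proposition.

\begin{proposition}\label{pers}
There is $k_0=k_0(p,\beta)>0$ such that, for admissible $t$,
\[
\pro\big(\alpha(t)\geq\tfrac12,\ \cK(t)\leq k_0\big)\to0.
\]
\end{proposition}

We begin by describing the wells of equilibrium depth. Let $q\in(q_d,1)$ solve $p\beta^2q^{p-2}(1-q)=1$. The minimum in \eqref{betad} is non-degenerate, so $d=q-q_d$ is of order $\sqrt\delta$. Put
\[
r_0=\sqrt{q_d},\qquad r_1=\sqrt{q_d+d/2},\qquad r_2=\sqrt q,\qquad\kappa=\sqrt{p(p-1)},
\]
and
\[
\mathsf e(r)=\beta r^p+\sqrt{p(1-r^2)},\qquad E_*=\mathsf e(r_2).
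\]
The derivative $\mathsf e'(\sqrt s)$ has the sign of $p\beta^2s^{p-2}(1-s)-1$. Hence $\mathsf e(r_1)<E_*$. Define also
\[
W(s)=\beta E_*s^{p/2}+\frac12\log(1-s)-\frac{\beta^2}2\big(s^p+ps^{p-1}(1-s)\big),
\]
which is the Thouless--Anderson--Palmer free energy of a band, and $\zeta(s)=\kappa\beta s^{p/2-1}(1-s)$. Direct computation, with $\zeta_*=\zeta(q)$, gives
\begin{equation}\label{alg}
\begin{gathered}
\zeta_*^2=(p-1)(1-q)=1-(p-1)d,\qquad pE_*/\kappa=\zeta_*+\zeta_*^{-1},\\
W(q)=\tfrac12\big(\beta^2q^p+q+\log(1-q)\big),\qquad W'(s)=\frac{(\zeta(s)-\zeta_*)(\zeta_*^{-1}-\zeta(s))}{2(1-s)}.
\end{gathered}
\end{equation}
On $[q_d,q]$ we have $\zeta'\leq-c$, because $q_d>(p-2)/p$. Also $\zeta(q_d)=\beta/\beta_d=1+O(d^2)$ and $\zeta_*^{-1}\geq1+d$. So for small $\delta$ we have $W'(s)\geq cd(q-s)$ on $[q_d,q]$, with $c$ depending only on $p$. We can therefore choose $c_0=c_0(p)\leq1$ so that
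\begin{equation}\label{gamma}
\Gamma:=W(q)-W(r_1^2)\geq4c_0\delta^{3/2}.
\end{equation}
For small $\delta$, admissible time scales then satisfy $\gamma+\varepsilon\leq\Gamma/2$.

Fix $E_1<E_*$ so close to $E_*$ that
\[
E_1>\mathsf e(r_1),\qquad pE_1/\kappa>2,\qquad\beta(E_*-E_1)\leq\Gamma/4.
\]
Let $\cC$ be the set of critical points $z$ of $H$ on $\sn$ with $H(z)\geq NE_1$, and let
\[
\cT=\{x:\ R(x,z)\geq r_1\text{ for some }z\in\cC\}.
\]
The first lemma says that these wells have not yet been reached.

\begin{lemma}\label{wells}
If $t$ is admissible, then $\E\,m(\cT)\to0$.
\end{lemma}

\begin{proof}
Let $A_z=\{x:r_0\leq R(x,z)\leq r_1\}$ and $Z=\sum_{z\in\cC}\int_{A_z}w\,dx$. We bound $\E[Z;\Omega_N^0]$ by the weighted Kac--Rice formula \cite[Theorem 6.4]{AW}, following \cite{ABC}.

The variables $H(z)$ and $\nabla H(z)$ are independent and centered, with variance $N$ and covariance $p\,\mathrm{Id}$. If $H(z)=NE$, the spherical Hessian at $z$ is the compression of $H''(z)-pE$ to the tangent space. On $\Omega_N^0$ the spectrum of $H''(z)/\kappa$ is bounded, and by \eqref{free} it is uniformly close to the semicircle law $\rho_{sc}$ on $[-2,2]$. So the absolute value of the determinant is at most $\exp(N\int\log|pE-\kappa\lambda|\,\rho_{sc}(d\lambda)+o(N))$. Together, the volume of $\sn$, the Gaussian densities and the determinant contribute at most $e^{N\Sigma(E)+o(N)}$, where
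\[
\Sigma(E)=\frac12+\frac12\log(p-1)-\frac{E^2}2+\int\log\Big|\frac{pE}\kappa-\lambda\Big|\,\rho_{sc}(d\lambda).
\]
Given $H(z)=NE$ and $\nabla H(z)=0$, the value of $H$ at overlap $\sqrt s$ with $z$ has mean $NEs^{p/2}$ and variance $N(1-s^p-ps^{p-1}(1-s))$. Hence
\[
\frac1N\log\E[Z;\Omega_N^0]\leq\sup_{E\geq E_1,\ q_d\leq s\leq r_1^2}\big\{\Sigma(E)+W(s)+\beta(E-E_*)s^{p/2}\big\}+o(1).
\]
If $pE/\kappa=y+y^{-1}$ with $0<y\leq1$, the integral in $\Sigma$ equals $y^2/2-\log y$, and $\Sigma'(E)=-E+py/\kappa$. So $\Sigma$ is concave on $[E_1,\infty)$. By \eqref{alg}, $\Sigma(E_*)=-W(q)$ and $\Sigma'(E_*)=-\beta q^{p/2}$. The expression in braces is thus at most
\[
W(s)-W(q)-\beta(E-E_*)(q^{p/2}-s^{p/2})\leq-3\Gamma/4.
\]
By Markov's inequality, $Z\leq e^{-2\Gamma N/3}$ with probability tending to one.

We now construct a slow function that points towards the nearby wells. Let $\chi_z$ be a smooth cutoff function of $R(\cdot,z)$, equal to $1$ for $R\geq r_1$ and to $0$ for $R\leq r_0$. Put
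\[
\Psi(x)=\frac{\sum_{z\in\cC}\chi_z(x)^2\,\hat z}{1+\sum_{z\in\cC}\chi_z(x)^2}.
\]
Then $|\Psi|\leq1$ and $\langle\Psi(x),\hx\rangle\geq\frac12r_0\mathbf 1_\cT(x)$. By the Cauchy--Schwarz inequality, $|\nabla\Psi|^2\leq16\sum_z|\nabla\chi_z|^2$, so $\cE(\Psi)\leq CZ$. Since $\gamma+\varepsilon\leq\Gamma/2$, both $e^{\varepsilon N}\cE(\Psi)$ and $t\,\cE(\Psi)/M$ tend to zero in probability.

Let $\bar\Psi=\nu(\Psi)$. By \eqref{WP} and \eqref{tr2}, $m(|\Psi-\bar\Psi|)\to0$ in probability. Finally,
\[
\tfrac12r_0\,m(\cT)\leq m(|\Psi-\bar\Psi|)+\int|\langle\bar\Psi,\hx\rangle|\,dm\leq m(|\Psi-\bar\Psi|)+|Q|^{1/2},
\]
and Proposition \ref{orth} finishes the proof.
\end{proof}

To detect a nearby well we use
\[
F_r(J,x)=\frac1N\max_{R(z,x)=r}H(z),\qquad F=\min\big(F_{r_2}-E_1,\ E_1-F_{r_1}\big).
\]
The function $F$ is $N^{-1/2}$-Lipschitz in $J$. If $F(J,x)>0$, the maximum of $H$ on the cap $\{R(\cdot,x)\geq r_1\}$ exceeds $NE_1$ and is attained in its interior. Thus
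\begin{equation}\label{FT}
F(J,x)\leq0\qquad\text{for }x\notin\cT.
\end{equation}

For fixed $x$, the \emph{planted law} $\pro_x$ of $J$ has density $w(x)$ with respect to $\pro$. It is Gaussian, with mean $\beta\sqrt N\hx^{\otimes p}$ and identity covariance. Let $\pi_x$ be the orthogonal projection of $(\R^N)^{\otimes p}$ onto the orthogonal complement of $(x^\perp)^{\otimes p}$. It selects the couplings that involve the direction of $x$. Define
\[
\bar F(J,x)=\E_x\big[F(J,x)\,\big|\,(1-\pi_x)J\big],\qquad f_*=\min\big(E_*-E_1,\ E_1-\mathsf e(r_1)\big)>0.
\]
The second lemma says that resampling these couplings creates a well.

\begin{lemma}\label{resample}
If $t$ is admissible, then $\E\int|\bar F(J,x)-f_*|\,m(dx)\to0$.
\end{lemma}

\begin{proof}
Let $r\in\{r_1,r_2\}$. Write the points at overlap $r$ with $x$ as $z=rx+\sqrt{1-r^2}\,y$, with $y\in\sn\cap x^\perp$. After $\pi_xJ$ is resampled from $\pro_x$, the value at $z$ is $N\beta r^p+K(y)$, where
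\[
K(y)=(1-r^2)^{p/2}H(y)+H^{\rm new}(y).
\]
Here $H^{\rm new}$ is a centered Gaussian field, independent of $J$, with covariance
\[
N\big[(r^2+(1-r^2)R)^p-(1-r^2)^pR^p\big].
\]
We can take it to be the restriction to $x^\perp$ of one field on all of $\sn$ with this covariance. Then $K$ does not depend on $x$.

Up to a random constant of order $\sqrt N$, $K$ is a mixed spherical Hamiltonian with mixture $\xi_r(s)=(r^2+(1-r^2)s)^p-r^{2p}$. Since $r^2>q_d$, we have $\xi_r''(1)<\xi_r'(1)$. For any mixture with this property, $N^{-1}\max_{\sn}K\to\xi_r'(1)^{1/2}$ in probability, by \cite[Theorem 1.1]{BCNS}; see also \cite{CS}. Here the limit is $\sqrt{p(1-r^2)}$. By Gaussian concentration the convergence holds in $L^1$.

It remains to restrict the maximum to $x^\perp$. Let $y_*$ be a maximizer of $K$, and let $\Lambda\sqrt N$ be the Lipschitz constant of $K$, so that $\E\Lambda^2\leq C$. Moving $y_*$ to the nearest point of $\sn\cap x^\perp$ lowers $K/N$ by at most $2\Lambda|R(y_*,x)|$. Whatever $y_*$ is,
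\[
\int|R(y_*,x)|\,m(dx)\leq|Q|^{1/2}.
\]
By Proposition \ref{orth}, the resampled value of $F_r$ converges to $\mathsf e(r)$ in $L^1$, for the joint integration over $J$, $m$ and $H^{\rm new}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pers}]
Define $k_0$ by $2\sqrt p\,\beta(2k_0)^{1/4}=f_*/8$. Let $\chi=\chi(J)\in[0,1]$ be a fixed smooth function of $(\alpha,\cK)$. We take it equal to $1$ if $\alpha\geq\frac12$ and $\cK\leq k_0$, and equal to $0$ if $\alpha\leq\frac14$ or $\cK\geq2k_0$. We must show that $\E\chi\to0$.

We first bound the gradient of $\chi$. Denote by a dot the derivative in a unit direction of $J$. Then $|\dot w|\leq\beta\sqrt Nw$, and $\|\dot u\|_t\leq\beta\sqrt N+\|e\|$ by Lemma \ref{deriv}. We have $\alpha=\|u\|_w^2$ and
\[
\cK=\max_Y\big\{2\langle uX,Y\rangle_w-\|Y\|_t^2\big\},
\]
where the maximizer satisfies $\|Y\|_t\leq1$. Differentiating these expressions gives
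\begin{equation}\label{gradchi}
|\nabla_J\chi|\leq C(\sqrt N+\|e\|).
\end{equation}

For a Gaussian vector with identity covariance, $|\operatorname{Cov}(g,F)|\leq\operatorname{Lip}(F)\,\E|\nabla g|$. This follows from the Ornstein--Uhlenbeck representation of the covariance. Apply it under $\pro_x$, conditionally on $(1-\pi_x)J$, with $g=\chi u(x)^2$. After integration in $x$ we get
\begin{equation}\label{stein}
\E\int\chi(\bar F-F)\,dm\leq2\,\E\Big[\chi\int u\,|\pi_xU(x)|\,w\,dx\Big]+\frac1{\sqrt N}\E\int|\pi_x\nabla_J\chi|\,dm,
\end{equation}
where $U=N^{-1/2}\nabla_Ju$. By \eqref{alpha}, \eqref{FT} and Lemmas \ref{wells} and \ref{resample}, the left side is at least $f_*\E[\chi\alpha]-o(1)$. Here we also used $\E\max_xF^2\leq C$.

For a symmetric tensor $S$ we have $|\pi_xS|\leq\sqrt p\,|S[\hx]|$, where $S[\hx]$ is the contraction with $\hx$ in the first index. The tensors $U(x)$ and $\nabla_J\chi$ are symmetric, because $u$ and $\chi$ depend on $J$ only through $H$. For a tensor that does not depend on $x$, $\int|S[\hx]|\,dm\leq|S|\,|Q|^{1/2}$. So the last term in \eqref{stein} tends to zero, by \eqref{gradchi} and Proposition \ref{orth}.

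For the other term, choose unit tensors $n(x)$ with $|U(x)[\hx]|=\langle U(x),\hx\otimes n(x)\rangle$, and put $V=u\,\hx\otimes n$. Then
\[
\int u\,|U[\hx]|\,w\,dx=\langle U,V\rangle_w=\langle U,GV\rangle_t\leq\|U\|_t\,\langle V,GV\rangle_w^{1/2}.
\]
By Lemma \ref{deriv}, $\|U\|_t\leq\beta+\|e\|$. The kernel $G$ is non-negative, and $\langle V(x),V(y)\rangle\leq u(x)u(y)|R(x,y)|$. So \eqref{defK} and the Cauchy--Schwarz inequality give $\langle V,GV\rangle_w\leq\cK^{1/2}$. Altogether,
\[
\tfrac14f_*\,\E\chi\leq f_*\E[\chi\alpha]\leq2\sqrt p\,\beta\,\E[\chi\cK^{1/4}]+o(1)\leq\tfrac18f_*\,\E\chi+o(1).
\]
Hence $\E\chi\to0$.
\end{proof}

\section{Cooling results}

In this section we prove Lemma \ref{reg} and Proposition \ref{cool}.

\begin{proof}[Proof of Lemma \ref{reg}]
A net argument shows that the injective norm of $J$ is at most $C\sqrt N$ with probability at least $1-e^{-cN}$. This event is convex, and it implies the bounds on the derivatives.

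Fix $x_1,\dots,x_k$. On the orthogonal complement of these points, the matrices $H''(x_i)$ are jointly Gaussian GOE matrices. The covariance of their off-diagonal entries is $\xi''(R(x_i,x_j))/N$. So they are linear combinations, with bounded coefficients, of $k$ independent GOE matrices. For fixed points, \eqref{free} then holds in probability by Voiculescu's theorem \cite[Theorem 5.4.2]{AGZ}.

On the convex event above, the left side of \eqref{free} is $(C/N)$-Lipschitz in $J$. By Gaussian concentration, an error larger than a fixed constant occurs on that event with probability at most $e^{-cN^2}$. This allows a union bound over a net of $\sn^k$ with $e^{O(N)}$ points. The bound on third derivatives extends the estimate from the net to all points. Finally, let the tolerance tend to zero and the range of $k$ to infinity, slowly with $N$.
\end{proof}

The main step is a lower bound on $H$ under measures that are almost stationary. For a smooth positive probability density $\lambda$, let
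\[
\mathcal I_b(\lambda)=\int|\nabla\log(\lambda/w_b)|^2\,d\lambda.
\]

\begin{lemma}\label{energy}
Along a sequence $N\to\infty$, let $J\in\Omega_N^0$ and $b_N\to b\in(0,\beta]$. Suppose that $\lambda=\lambda_N$ satisfies a Poincar\'e inequality with constant $o(N)$, and that $\mathcal I_{b_N}(\lambda)=o(N)$. Then
\[
\liminf\frac1N\int H\,d\lambda\geq b-2(b-\beta_d)_+.
\]
\end{lemma}

\begin{proof}
In this proof $\sigma(s)$ and $P_s$ refer to the dynamics at inverse temperature $b_N$, started from $\lambda$ at time $0$. All estimates are for bounded times. We may assume that $N^{-1}\lambda(H)\to E$.

\emph{Stationarity.} By \eqref{BE}, $\mathcal I_{b_N}(\lambda P_s)\leq C\mathcal I_{b_N}(\lambda)=o(N)$. Integration by parts gives
\[
\Big|\frac d{ds}\lambda P_s(f)\Big|\leq\|\nabla f\|_\infty\,\mathcal I_{b_N}(\lambda P_s)^{1/2}.
\]
This is $o(1)$ for $f=H/N$ and for $f=\langle\hx,P_\tau\hx\rangle$, whose gradients are $O(N^{-1/2})$. Put $k_N(\tau)=\lambda(\langle\hx,P_\tau\hx\rangle)$. The Poincar\'e inequality for $\lambda$ and \eqref{BE} show that the variances of $H(\sigma(s))/N$ and $R(\sigma(s),\sigma(s+\tau))$ tend to zero. Hence, in probability,
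\begin{equation}\label{conc}
H(\sigma(s))/N=E+o(1),\qquad R(\sigma(s),\sigma(s+\tau))=k_N(\tau)+o(1).
\end{equation}

Let $f$ and $g$ be vector-valued functions of the form $P_s\hx$. They are bounded by $1$, and their differentials have operator norm $O(N^{-1/2})$. Integration by parts gives
\begin{equation}\label{ibp}
\int\langle f,L_{b_N}g\rangle\,d\lambda=-\sum_i\int\nabla f_i\cdot\nabla g_i\,d\lambda+o(1).
\end{equation}
The main term is symmetric in $f$ and $g$. So the derivative in $s$ of $\lambda(\langle P_s\hx,P_{\tau-s}\hx\rangle)$ is $o(1)$, and comparing $s=0$ with $s=\tau/2$ gives $k_N(\tau)\geq-o(1)$. Also by \eqref{ibp},
\[
k_N'=-\rho_N+o(1),\qquad\rho_N(\tau)=\frac1N\sum_i\int\nabla x_i\cdot\nabla P_\tau x_i\,d\lambda.
\]
The function $\rho_N$ is bounded. Along a subsequence, $k_N$ therefore converges locally uniformly to a function $k\geq0$ with $k(0)=1$.

\emph{The response equation.} We use the formula $dP_\tau f=\mathbf E[df(\sigma(\tau))\,\mathcal W_\tau]$, where $\mathcal W$ is the damped parallel translation \cite[Section 2.2]{Wang}. It gives $\rho_N(\tau)=N^{-1}\mathbf E\tr\mathcal W_\tau$. As an $N\times N$ matrix, $\mathcal W$ starts from the tangent projection, has bounded operator norm, and solves the Stratonovich equation
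\[
d\mathcal W=(b_N\nabla^2H-\mathrm{Ric})\mathcal W\,d\tau-N^{-1}\sigma\,(\circ\,d\sigma)^{\top}\mathcal W.
\]
Here $\mathrm{Ric}=(N-2)/N$, and $\nabla^2H$ is the compression of $H''-pH/N$ to the tangent space. Compare $\mathcal W$ with the solution of
\[
\mathcal V'=\big(b_NH''(\sigma)-1-pb_NH(\sigma)/N\big)\mathcal V,\qquad\mathcal V_0=\mathrm{Id}.
\]
In It\^o form, the two equations differ by bounded drift terms that have rank one or norm $O(1/N)$, and by a martingale whose Hilbert--Schmidt quadratic variation is $O(1)$. By Gronwall's lemma, $\mathbf E|\mathcal W_\tau-\mathcal V_\tau|^2=O(1)$. So the normalized traces have the same limit.

Expand $\mathcal V$ in its Dyson series, and use \eqref{free} and \eqref{conc}. With $z=1+pbE$, we find that $\rho_N$ converges to
\[
\rho(\tau)=e^{-z\tau}\sum_{n\geq0}b^{2n}\int_{0<s_1<\dots<s_{2n}<\tau}\ \sum_\pi\prod_{\{i,j\}\in\pi}\xi''\big(k(|s_j-s_i|)\big)\,ds.
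\]
In particular $\rho\geq0$, $\rho(0)=1$ and $k'=-\rho$. Decomposing a non-crossing pairing according to the partner of its last point gives
\[
\rho'(\tau)=-z\rho(\tau)+b^2\int_0^\tau\xi''(k(s))\rho(s)\rho(\tau-s)\,ds.
\]

\emph{The long-time limit.} The function $k$ decreases to some $a\in[0,1)$, and $\int_0^\infty\rho=1-a$. By the last equation $\rho'$ is integrable, so $\rho(\infty)=0$. Integrating it over $(0,\infty)$ gives
\[
z=\frac1{1-a}+b^2\big(\xi'(1)-\xi'(a)\big).
\]
By \eqref{betad}, $a/(p(1-a))\geq\beta_d^2a^{p-1}$. Hence
\[
b-E=ba^{p-1}-\frac a{pb(1-a)}\leq\frac{b^2-\beta_d^2}b\,a^{p-1}\leq2(b-\beta_d)_+.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{cool}]
Let $\Omega_N=\Omega_N^0\cap\{\int w\,dx\leq e^{\eta N}\}$. Its probability is as claimed, by Markov's inequality. The uniform measure on $\sn$ has a bounded Poincar\'e constant. By \eqref{BE}, on $\Omega_N^0$ all the measures $\nu_s$, $-T\leq s\leq0$, satisfy a Poincar\'e inequality with a constant $C_T$ independent of $N$.

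(i) Let $\psi_s=\log(\nu_s/w_{b(s)})$. Then $\psi_{-T}=0$ and
\begin{equation}\label{psi}
\partial_s\psi=L_{b}\psi+|\nabla\psi|^2-\frac\beta T(H-bN),\qquad b=b(s).
\end{equation}
Put $E(s)=\nu_s(H)/N$. The relative entropy evolves by
\begin{equation}\label{ent}
\frac d{ds}\nu_s(\psi_s)=-\mathcal I_{b}(\nu_s)+\frac{\beta N}T\big(b-E(s)\big).
\end{equation}
Since $|E|\leq C$ and $\nu_0(\psi_0)\geq-\log\int w\,dx$, we get $\int_{-T}^0\mathcal I_{b(s)}(\nu_s)\,ds\leq CN$, with $C$ independent of $T$.

Fix $\iota>0$. By Lemma \ref{energy} there is $\iota'>0$, independent of $T$, with the following property: for $N\geq N(T)$, the conditions $b(s)\geq\iota$ and $\mathcal I_{b(s)}(\nu_s)\leq\iota'N$ imply
\[
b(s)-E(s)\leq2(b(s)-\beta_d)_++\iota.
\]
Indeed, otherwise we could pick counterexamples with $\iota'\to0$ and $C_T/N\to0$. The bound on $\mathcal I$ fails for a set of times of length at most $C/\iota'$. Integrating \eqref{ent}, we obtain
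\[
\nu(\psi_0)\leq N\Big(\delta^2+C\iota+\frac C{\iota'T}\Big).
\]
This is at most $\frac54\delta^2N$ if $\iota$ is small and $T\geq T_0$.

By \eqref{psi} and Bochner's formula, $\phi=|\nabla\psi|^2$ satisfies
\[
\partial_s\phi\leq L_b\phi+2\nabla\psi\cdot\nabla\phi+C\phi+CN.
\]
The maximum principle gives $|\nabla\psi_0|\leq C\sqrt N$. A Poincar\'e inequality implies exponential concentration of Lipschitz functions \cite[Section 4.4]{BGL}. Hence $\nu(\{\psi_0>\varepsilon N\})\leq\nn$.

(ii) Split the integrals according to whether $\nu\leq e^{\varepsilon N}w$. Since $\|f-P_1f\|_w^2\leq\cE(f)$,
\[
\int(f-P_1f)^2d\nu\leq e^{\varepsilon N}\cE(f)+\nn\|f\|_\infty^2.
\]
Since $\cE(P_1f)\leq\cE(f)$ and $|\nabla P_1f|\leq C\|f\|_\infty$,
\[
\Var_\nu P_1f\leq C_T\int|\nabla P_1f|^2d\nu\leq C_Te^{\varepsilon N}\cE(f)+\nn\|f\|_\infty^2.
\]
These two bounds give \eqref{WP}.

(iv) The first bound follows from \eqref{psi} and the maximum principle. For a unit tensor $a$, let $h_a(x)=\sqrt N\langle a,\hx^{\otimes p}\rangle$, so that $|\nabla h_a|\leq p$. By Girsanov's theorem, the derivative of $\log\nu_s(x)$ in the direction $a$ is the conditional mean, given $\sigma(s)=x$, of
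\[
\mathcal M_a(s)=\frac1{\sqrt2}\int_{-T}^sb(r)\nabla h_a(\sigma(r))\cdot dB_r.
\]
Here $B$ is the driving Brownian motion. This martingale is centered and has bounded quadratic variation, which proves (iv).

(iii) Let $\bar x(s)=\int x\,d\nu_s$ and $y(s)=\E|\bar x(s)|^2/N=\E\,\bar x_1(s)^2$. By reflection symmetry, $\bar x_1(s)$ has conditional mean zero given the couplings $J_I$ with $1\notin I$. The Gaussian Poincar\'e inequality gives
\[
y(s)\leq\E\sup_a\mathbf{Cov}\big(\sigma_1(s),\mathcal M_a(s)\big)^2,
\]
where $a$ ranges over unit tensors supported on $\{I:1\in I\}$. For such $a$,
\[
|\nabla h_a|^2\leq C\langle a',\hx^{\otimes(p-1)}\rangle^2+C\hx_1^2
\]
for a tensor $a'$ with $|a'|\leq1$. The first term bounds the derivative in $x_1$, and the second bounds the others. On $\Omega_N^0$, the Poincar\'e inequality gives $\Var_{\nu_s}x_1\leq C$ and
\[
\int\langle a',\hx^{\otimes(p-1)}\rangle^2d\nu_r\leq\Big(\iint R^2\,d\nu_r\,d\nu_r\Big)^{1/2}\leq\frac{|\bar x(r)|^2}N+\frac C{\sqrt N}.
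\]
Also $\E\,\nu_r(\hx_1^2)=1/N$, and the complement of $\Omega_N^0$ contributes at most $CNe^{-cN}$. Hence $y(s)\leq C\int_{-T}^sy(r)\,dr+CN^{-1/2}$, and $y(0)\to0$ by Gronwall's lemma. On $\Omega_N^0$, for every $z$, the variable $R(\cdot,z)$ has variance at most $C/N$ under $\nu$, and its mean is at most $|\bar x(0)|/\sqrt N$ in absolute value. This proves (iii).
\end{proof}

\section{Proofs of Theorem 1 and Theorem 2}

\subsection{Proof of Theorem \ref{thm2}}
(i) By Proposition \ref{pers}, it suffices to show that
\begin{equation}\label{Kalpha}
\cK\leq\sqrt{(1-\alpha)\cK}+o(1)\qquad\text{in probability.}
\end{equation}
Work on $\Omega_N$ and let $Z=G(\tv X)$. Then $|Z|\leq2$, and by Proposition \ref{renew}(ii),
\[
\|Z\|_t^2=\langle\tv X,Z\rangle_w=M(\cK+\nn),\qquad\tnu(Z)=M^{-1}\int\tv^2X\,w\,dx=Q+\nn.
\]
By \eqref{WP}, $\Var_\nu Z\leq\nn$, and so $\tnu(|Z|)\leq|Q|+\nn$. Testing \eqref{tv} against $|Z|$ gives
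\[
\cK-\nn\leq\frac{\langle\tv,|Z|\rangle_w}M=\tnu(|Z|)-\frac{t\,\cE(\tv,|Z|)}M\leq|Q|+\sqrt{(1-\alpha)\cK}+\nn.
\]
With Proposition \ref{orth}, this proves \eqref{Kalpha}.

(ii) Call $t$ \emph{regular} if $M(st)\leq s^{1/4}M(t)$ for all $s\geq1$. At a regular time, $\alpha(t)\geq3/4$. The function $y\mapsto\log M(e^y)$ is continuous and non-decreasing. On $\Omega_N$ its total increase is at most $(\varepsilon+\eta)N$, by \eqref{Mbounds}. The rising sun lemma gives
\begin{equation}\label{sun}
\mathrm{Leb}\{\gamma:\ e^{\gamma N}\text{ is not regular}\}\leq4(\varepsilon+\eta)=6.4\,\delta^2.
\end{equation}
This proves (ii).\qed

\subsection{Bounds at fixed times}
The quantities $\cK$ and $M$ describe the process at exponentially distributed times. The next two lemmas convert them into bounds on $C_N$.

\begin{lemma}\label{lower}
There are $A>1$ and $c,C>0$, depending only on $k_0$, with the following property. On $\Omega_N$, if $t\geq t_-$ and $\cK(t)\geq k_0$, then
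\[
C_N(At,\theta)\geq c\,e^{-C\theta}\qquad\text{for all }\theta>0.
\]
\end{lemma}

\begin{proof}
We use two elementary facts. First, if $\|Y\|_t\leq1$, $\|h\|_w\leq1$ and $\langle Y,h\rangle_w\geq a>0$, then
\begin{equation}\label{slow}
\langle h,P_{st}h\rangle_w\geq\tfrac14a^2e^{-4s/a^2}\qquad\text{for all }s\geq0.
\end{equation}
Indeed, the spectral projection of $Y$ onto $\{-tL>4/a^2\}$ has norm at most $a/2$. So the complementary projection of $h$ has norm at least $a/2$. Second, for $f,g\geq0$,
\begin{equation}\label{min}
\langle f,g\rangle_w\leq\|\min(f,g)\|_w\big(\|f\|_w+\|g\|_w\big).
\end{equation}

Let $\tu=\tv/\sqrt M$ and $Y=G(\tu X)$. Then $\|Y\|_t^2=\langle\tu X,Y\rangle_w\in[k_0/2,1]$. Let
\[
B=\{x:\ \langle Y(x),X(x)\rangle\geq k_0\tu(x)/4\}.
\]
The complement of $B$ contributes at most $k_0/4$ to $\langle\tu X,Y\rangle_w$. Hence $\|\mathbf 1_B\tu\|_w\geq k_0/4$.

We show that the process is in $B$ with positive probability at a fixed time. Put
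\begin{equation}\label{gs}
g_s=P_{st}(1-tL)\tu=\sqrt M\,(\tnu P_{st})/w\geq0.
\end{equation}
By the spectral theorem, $\tu=\int_0^\infty e^{-s}g_s\,ds$ and $\|g_s\|_w\leq1+s^{-1/2}$. So if $A$ is large, there is $s\in[1/A,A]$ with $\langle\mathbf 1_B\tu,g_s\rangle_w\geq k_0^2/32$. By \eqref{min}, the function $h=\min(\mathbf 1_B\tu,g_s)$ has $\|h\|_w\geq c$.

Since $\langle\tu,h\rangle_w\geq\|h\|_w^2$, \eqref{slow} gives $\langle h,P_{(A-s)t}h\rangle_w\geq c$. By \eqref{min} again, $h'=\min(h,P_{(A-s)t}h)$ satisfies
\[
\|h'\|_w\geq c,\qquad h'\leq\mathbf 1_B\tu,\qquad h'\leq g_A.
\]
By the definition of $B$, $\langle Y,h'X\rangle_w\geq\frac14k_0\|h'\|_w^2$. So \eqref{slow} gives
\[
c\,e^{-C\theta}\leq\iint R(x,y)^2\,h'(x)h'(y)\,P_{\theta At}(x,dy)\,w(x)\,dx.
\]
Finally $h'w\leq g_Aw\leq2\sqrt M\,\nu_{At}$ and $h'\leq2/\sqrt M$. The right side is thus at most $4C_N(At,\theta)$.
\end{proof}

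\begin{lemma}\label{upper}
On $\Omega_N$, for $t\geq t_-$, $\theta\geq1$ and $t'\in[\theta^2t,4\theta^2t]$,
\[
C_N(t,\theta)\leq4\Big(\frac{M(t')}{\theta M(t)}\Big)^{1/2}+3\big(\theta\,|Q(t')|\big)^{1/2}+\nn.
\]
\end{lemma}

\begin{proof}
Primes denote objects at the time scale $t'$. Let $\varphi=\min(v',1)$ and $Y=P_{\theta t}(\varphi X)$. Then $|Y|\leq1$ and
\[
\cE(\varphi)\leq M'/t',\qquad\cE(Y)\leq\|\varphi\|_w^2/(\theta t)\leq M'/(\theta t).
\]
By the Markov property,
\[
C_N(t,\theta)=\int\langle X,P_{\theta t}X\rangle\,d\nu_t\leq\nu_t(|Y|)+\nu_{(1+\theta)t}(1-\varphi).
\]
Apply \eqref{tr1} to the first term at the scale $t$, and to the second at the scale $(1+\theta)t$. Since $M$ is non-decreasing and $\nu(1-\varphi)\leq\nn$, we get
\[
C_N(t,\theta)\leq\nu(|Y|)+(\sqrt2+2)\Big(\frac{M'}{\theta M(t)}\Big)^{1/2}+\nn.
\]
By \eqref{WP}, $\nu(|Y|)\leq|\tnu'(Y)|+\nn$. Let $g$ be the function \eqref{gs} at the scale $t'$, with $s=\theta t/t'$. Then $\|g\|_w\leq3\sqrt\theta$ and
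\[
\tnu'(Y)=\int\frac\varphi{\sqrt{M'}}\,g\,X\,w\,dx.
\]
Since $\varphi/\sqrt{M'}\leq u'$, the Cauchy--Schwarz inequality gives
\[
|\tnu'(Y)|^2\leq\|g\|_w^2\Big(\iint R^4\,dm'\,dm'\Big)^{1/2}\leq9\theta\,|Q(t')|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We may assume $\theta_0\geq1$. Let $A$ be as in Lemma \ref{lower}. For $\gamma\in[2\delta^2,c_0\delta^{3/2}]$ put $t=e^{\gamma N}$, and call $\gamma$ \emph{good} if
\begin{enumerate}
\item[(a)] $t/A$ is regular;
\item[(b)] $\alpha(t/A)<\frac12$ or $\cK(t/A)>k_0$;
\item[(c)] $|Q(4^jt)|\leq\theta_0^{-3/2}$ for all integers $j\geq0$ with $4^j\leq4\theta_0^2$.
\end{enumerate}
On $\Omega_N$, condition (a) fails on a set of measure at most $6.4\,\delta^2$, by \eqref{sun}. For each fixed $\gamma$, conditions (b) and (c) hold with probability tending to one, by Propositions \ref{pers} and \ref{orth}. By Fubini's theorem and dominated convergence, the measure of the set where they fail tends to zero in probability. We also discard the interval $(0,2\delta^2)$. So, with probability tending to one, $\Omega_N$ holds and every $\gamma\in(0,c_0\delta^{3/2}]$ outside a set of measure $9\delta^2$ is good.

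Let $\gamma$ be good. By (a), $\alpha(t/A)\geq3/4$, and then $\cK(t/A)>k_0$ by (b). Lemma \ref{lower}, applied at the time $t/A$, gives the lower bound in \eqref{main}.

The upper bound is trivial for $\theta\leq1$. For $1\leq\theta\leq\theta_0$, choose $t'=4^jt$ in $[\theta^2t,4\theta^2t]$. By (a),
\[
M(t')/M(t)\leq M(t')/M(t/A)\leq(4A\theta^2)^{1/4}.
\]
Lemma \ref{upper} and (c) now give, for $N$ large,
\[
C_N(t,\theta)\leq4(4A)^{1/8}\theta^{-1/4}+3\theta_0^{-1/4}+\nn\leq C\theta^{-1/4}.
\]
The constants depend only on $k_0$, and hence only on $p$ and $\beta$.\qed

\end{document}
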